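\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\htt}{ht}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\K{\mathcal{K}}
\def\bn{\mathbf{n}}
\def\bu{\mathbf{u}}
\def\bd{\mathbf{d}}
\def\per{\mathrm{per}}

\title[Twisted symmetric square $L$-functions]{Subconvex bounds for twisted symmetric square $L$-functions and a power saving in quantum unique ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
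\begin{document}

\begin{abstract}
Let $\varphi$ be a Hecke--Maass cusp form on $\SL_2(\Z)$ of spectral parameter $\asymp T$, or a holomorphic Hecke eigenform of weight $\asymp T$. We prove the subconvex bound
\[
L(\ad\varphi\otimes\Psi,\tfrac12)\ll T^{1-\delta},
\]
with polynomial dependence on the even Hecke--Maass form $\Psi$. We deduce that the mass of every such $\varphi$ equidistributes with an error $O(T^{-\delta})$. The rates known before were logarithmic.

The proof converts a large $L$-value into an approximate symmetry of an automorphic distribution on $\GL_4$ under a Fourier integral operator. We rule out that symmetry by an induction on scales.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}
\subsection{Overview}
The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} is known for Hecke eigenforms on the modular surface, by work of Lindenstrauss \cite{Lin} and Soundararajan \cite{So}. Its holomorphic analogue is due to Holowinsky and Soundararajan \cite{HS}. One expects the error to decay like a power of the eigenvalue or weight. This amounts to a case of the subconvexity problem in which the conductor drops. We settle that case here.

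\subsection{Context}
Let $\varphi$ be a cuspidal Hecke eigenform on $\SL_2(\Z)$. Put $T:=2t_\varphi$ if $\varphi$ is a Maass form of eigenvalue $1/4+t_\varphi^2$. If $\varphi$ is holomorphic, let $T+1$ be its weight. Let $\mu_\varphi$ be the probability measure on $\SL_2(\Z)\backslash\mathbb H$ given by its $L^2$-mass. For a fixed even Hecke--Maass cusp form $\Psi$, Watson's formula \cite{Wa} and \cite{HL} give
\begin{equation}\label{eq:watson}
|\mu_\varphi(\Psi)|^2=T^{-1+o(1)}L(\Psi,\tfrac12)\,L(\ad\varphi\otimes\Psi,\tfrac12).
\end{equation}
The convexity bound for the last factor is $T^{1+o(1)}$, which just fails to give decay.

Much is known on average. Luo--Sarnak \cite{LS} and Jung \cite{Ju} bound the sum of \eqref{eq:watson} optimally over windows of length $T^{1/3}$. Khan--Young \cite{KY} reach $T^{1/5}$ for Eisenstein observables. Nelson \cite{N1} treats the prime level aspect through half-integral weight periods. These results give a power saving outside a small set of forms. They do not remove that set, since even an optimal bound over a window of length one returns only convexity.

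For individual forms of level one the savings have been powers of $\log T$. See \cite{HS,ST}, and the recent work of Huang \cite{Hu}, Thorner and Zenz on Maass forms. Power savings were known for dihedral forms \cite{Sa} and for powerful levels \cite{NPS}. At prime level, cuspidal observables reduce to Eisenstein ones \cite{N2}. The spectral aspect theorems \cite{BB,N3} in higher rank require all archimedean parameters to be large. They do not apply to $\ad\varphi$, which has one parameter equal to zero.

\subsection{Main result}
\begin{theorem}\label{thm:main}
There are absolute constants $\delta,A>0$ such that for all $\varphi$ as above, all even Hecke--Maass cusp forms $\Psi$ on $\SL_2(\Z)$ and all $t\in\R$,
\begin{align*}
L(\ad\varphi\otimes\Psi,\tfrac12+it)&\ll (t_\Psi+|t|)^A\,T^{1-\delta},\\
|L(\ad\varphi,\tfrac12+it)|^2&\ll(1+|t|)^A\,T^{1-\delta}.
\end{align*}
\end{theorem}
The second bound is the case of the first in which $\Psi$ is an Eisenstein series. We prove the two together.

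\subsection{Application to mass equidistribution}
Let $\mu$ be the uniform probability measure and $\Delta\geq0$ the Laplacian.
\begin{theorem}\label{thm:que}
There are absolute constants $\delta,A>0$ such that for all $\varphi$ as above and all $F\in C_c^\infty(\SL_2(\Z)\backslash\mathbb H)$,
\[
\mu_\varphi(F)=\mu(F)+O\big(T^{-\delta}\|(1+\Delta)^AF\|_2\big).
\]
In particular, for some $\delta'>0$ one has $\mu_\varphi(B)\sim\mu(B)$ uniformly for balls $B$ of radius at least $T^{-\delta'}$ in a fixed compact set.
\end{theorem}
\begin{proof}
Expand $F$ spectrally. Odd forms contribute nothing. The upper bound in \eqref{eq:watson} holds with polynomial dependence on $t_\Psi$. The Rankin--Selberg formula similarly gives
\[
\mu_\varphi(E_{1/2+it})\ll(1+|t|)^{O(1)}T^{-1/2+o(1)}|L(\ad\varphi,\tfrac12+it)|.
\]
Now apply Theorem \ref{thm:main} and Weyl's law. For the last assertion, approximate $1_B$ from above and below.
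\end{proof}
\begin{remark*}
We have not computed $\delta$. The value given by the proof is very small.
\end{remark*}

\subsection{Method}
Squaring the $L$-function gives a problem on $\GL_4\times\GL_3$, with $\Pi=\Psi\boxplus\Psi$ on the larger group and $\pi=\ad\varphi$ on the smaller. If convexity were sharp, then their coefficients would correlate at length $T^4$. We read this as a correlation between two distributions on the flag variety of $\GL_4$, at frequency $T^{2/3}$. One is the automorphic distribution $\beta$ of $\Pi$. The other is built from $\pi$ and is fixed by certain unitary operators $V_w$, $w\in\Z^3$.

At precisely this frequency, the $V_w$ quantize nonlinear symplectic maps with bounded derivatives. So $\beta$ correlates with its image under such an operator and, by automorphy, under many conjugates of it. Long words in these conjugates have a very large number of distinct jets. We show that a vector spread evenly in phase space cannot correlate with that many of its images. The even spreading comes from Yang's effective version \cite{Ya} of Ratner's theorem, which is the one deep external input.

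The use of microlocalized vectors and of unipotent invariance follows Bernstein--Reznikov \cite{BR}, Michel--Venkatesh \cite{MV} and Nelson--Venkatesh \cite{NV}. The operators $V_w$ were suggested by the large sieve of Iwaniec--Li \cite{IL} and its use at special points by Young \cite{Yo} and Qi \cite{Qi}. The final step is in the spirit of Dolgopyat \cite{Do}, Bourgain--Gamburd \cite{BG} and Bourgain--Dyatlov \cite{BD}, but needs no sum-product theorem.

\section{Division of the proof}\label{sec:division}
We deduce Theorem \ref{thm:main} from four propositions, which are proved in \S\ref{sec:corr}--\S\ref{sec:basic}.

\subsection{Conventions}
We argue by contradiction along a sequence with $T\to\infty$. Put
\[
h:=T^{-2/3}.
\]
We write $X\preceq Y$ for $|X|\leq T^{o(1)}Y$, and call a quantity \emph{negligible} if it is $O(h^\infty)$. A vector or function is \emph{tame} if it is $\preceq1$, together with its derivatives of each fixed order. For matrices, bases and diffeomorphisms we require the same of the inverse.

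A \emph{symbol at scale $\rho$} is a compactly supported function with $\partial^\alpha a\preceq\rho^{-|\alpha|}$. To take $X\preceq1$ \emph{large enough} is to make it exceed a suitable power of the tame quantities chosen before it. The letter $c$ denotes small positive constants.

\subsection{Reduction to a Rankin--Selberg sum}\label{sec:reduction}
Let $\pi=\ad\varphi$, a cuspidal representation of $\GL_3$ \cite{GJ}. Suppose that Theorem \ref{thm:main} fails. By convexity there is then a sequence with $t_\Psi,t\preceq1$ and
\[
|L(\pi\otimes\tilde\Pi,\tfrac12+it)|\succeq T^2,\qquad \Pi=\Psi\boxplus\Psi\ \text{ or }\ 1\boxplus1\boxplus1\boxplus1.
\]
This persists if we twist the constituents of $\Pi$ by $|\cdot|^{i\tau_j}$ with $\tau_j\ll T^{-10}$, as we do in \S\ref{sec:beta}. Twisting $\Pi$ and changing $t$, we may also assume that its parameters at infinity are $(0,\mu_2,\mu_3,\mu_4)$. They are tame and purely imaginary.

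We have
\[
L(\pi\otimes\tilde\Pi,s)=\sum_{l,m,n\geq1}A_\pi(m,n)\overline{A_\Pi(l,m,n)}\,(l^3m^2n)^{-s}
\]
and, by \cite{Li},
\begin{equation}\label{eq:RS}
\sum_{l^3m^2n\leq x}\big(|A_\pi(m,n)|^2+|A_\Pi(l,m,n)|^2\big)\ll_\eps x(xT)^\eps.
\end{equation}
Split the series smoothly into dyadic pieces. Convexity on the lines $\mathrm{Re}(s)=1/2\pm1/10$ shows that the piece of length $N$ contributes $\preceq T^2\min(N/T^4,T^4/N)^{1/10}$. So there are $N=h^{-6+o(1)}$ and a tame $V\in C_c^\infty([1/2,2])$ with
\begin{equation}\label{eq:large}
\Big|\sum A_\pi(m,n)\overline{A_\Pi(l,m,n)}\,V(l^3m^2n/N)\Big|\succeq h^{-6}.
\end{equation}

\subsection{Phase space}
Matrices act on row vectors. Let $\F_d$ be the variety of flags $F_1\subset\dots\subset F_d=\R^d$, and write $\theta:=F_1$. A point of $T^*\F_d$ is a flag together with a matrix $\xi$ such that $F_i\xi\subseteq F_{i-1}$. If $\xi$ is regular, it determines the flag. The group acts by $g\cdot\xi=g\xi g^{-1}$.

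Put $G:=\SL_4(\R)$, $\Gamma:=\SL_4(\Z)$ and $\xi_0:=E_{21}+E_{32}+E_{43}$. The stabilizer of $\xi_0$ is $\pm Z$, where $Z=\{\exp(t_1\xi_0+t_2\xi_0^2+t_3\xi_0^3)\}$. A point has \emph{size} $\leq R$ if it equals $g\cdot\xi_0$ with $\|g^{\pm1}\|\leq R$.

We call $\xi$ \emph{cyclic} if the matrix with rows $e_4\xi^3,e_4\xi^2,e_4\xi,e_4$ has positive determinant. Scaling this matrix into $G$ and inverting gives an element $g_\xi$ with $g_\xi\cdot\xi_0=\xi$. It preserves the ray through $e_4$. A \emph{tame cyclic region} is a set on which $g_\xi$ is tame.

The flags with $e_4\notin F_3$ form a chart $\R^3\times\F_3$. Over it we use coordinates $(\bn,\bu,\zeta)$. Here $\bn$ records $F_3$, the dual variable is $\bu=e_4\xi\bmod e_4$, and $\zeta\in T^*\F_3$ is the restriction of $\xi$ to $F_3$. We write $\langle\,,\rangle_\per$ for the inner product on $(\R/\Z)^3\times\F_3$.

\subsection{Two distributions}
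Let $\sigma$ be the realization of $\Pi_\infty$ on $L^2(\F_4)$, and let $\Op$ denote quantization with parameter $h$. The automorphic realization of $\Pi$ gives a $\sigma(\Gamma)$-invariant distribution $\beta$. We show in \S\ref{sec:beta} that
\begin{equation}\label{eq:apriori}
\|\Op(a)\beta\|^2\preceq h^{-6}R^{O(1)}
\end{equation}
for symbols $a$ supported on points of size at most $R\leq h^{-c}$.

In \S\ref{sec:Vw} we define unitary operators $V_w$, $w\in\R^3$, on $L^2(\R^3\times\F_3)$. They shift the Fourier mode $\exp(2\pi iu\cdot\bn)$ from $u$ to $u+w$. For tame $w$, the operator $V_w$ is a tame Fourier integral operator. Its canonical map is the time $\pm2\pi$ flow of the Hamiltonian $\Phi_{e_4,w}$, where
\begin{equation}\label{eq:Phi}
\Phi_{e,w}(\xi):=\text{the coefficient of $e\xi^2$ when $w$ is written in the basis $(e\xi^i)$.}
\end{equation}
In \S\ref{sec:psi} we build from $\pi$ a periodic distribution $\psi$, defined microlocally on the cyclic set, such that
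\begin{equation}\label{eq:invariance}
V_w\psi=\psi\qquad(w\in\Z^3).
\end{equation}

\begin{proposition}\label{prop:corr}
Under \eqref{eq:large}, there is a tame periodic symbol $a$, supported on a tame cyclic region modulo $\Z^3$, with $|\langle\Op(a)\beta,\psi\rangle_\per|\succeq h^{-6}$.
\end{proposition}

\subsection{Flatness}
We call a distribution $F$ \emph{flat at scale $\rho$} on a region if
\[
\|\Op(a)F\|^2\preceq h^{-6}(\|a\|_2^2+\rho^{20})
\]
for all symbols $a$ at scale $\rho$ supported there.

\begin{proposition}\label{prop:flat}
There is an absolute $c_1>0$ such that $\psi$ is flat at scale $h^{c_1}$ on every tame cyclic region.
\end{proposition}

We cannot assert this for $\beta$, so we remove the part where it fails.

\begin{proposition}\label{prop:trunc}
There is an absolute $c_2>0$ with the following property. Let $\mathcal C$ be a tame cyclic region, $X\preceq1$, and $k=h^{-\epsilon}$ with $\epsilon>0$ small and fixed. There is a symbol $0\leq\bar\chi\leq1$ at scale $h^{c_1}$, which may be taken periodic on tame cyclic regions, with $\int_{\mathcal C}(1-\bar\chi)\leq1/X$. On the points of size at most $k^{10}$, the vector $\beta^\flat:=\Op(\bar\chi)\beta$ satisfies:
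\begin{enumerate}
\item $\beta^\flat$ is flat at scale $h^{c_2}$;
\item $\sigma(\gamma)\beta^\flat-\beta^\flat$ has norm $O(h^{-3}k^{-100})$ for $\gamma\in\Gamma$ with $\|\gamma^{\pm1}\|\leq k$.
\end{enumerate}
\end{proposition}

\subsection{The basic estimate}
\begin{proposition}\label{prop:basic}
Let $\epsilon$ be small enough in terms of $c_2$, and let $\beta^\flat$ satisfy (1) and (2). Let $0\neq w\in\Z^3$ be tame. Let $a$ be a tame symbol whose support, and the image of that support under the canonical map of $V_w$, lie in a tame cyclic region. Then it is impossible that
\begin{equation}\label{eq:impossible}
|\langle V_w\Op(a)\beta^\flat,\beta^\flat\rangle|\succeq h^{-6}.
\end{equation}
\end{proposition}

\subsection{Completion of the proof}
Take $a$ from Proposition \ref{prop:corr}. Let $\mathcal C$ be a tame cyclic region containing a $T^{-o(1)}$-neighborhood of its support modulo $\Z^3$. Apply Proposition \ref{prop:trunc} with $X$ large enough. By \eqref{eq:apriori} and Proposition \ref{prop:flat}, the symbol $a(1-\bar\chi)$ carries less than half of the correlation. Thus
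\[
|\langle F,\psi\rangle_\per|\succeq h^{-6},\qquad F:=\Op(a)\beta^\flat.
\]

Let $K\preceq1$ be large enough. Partition the sphere of directions of $\bu$ smoothly into caps $C$ of radius $K^{-6}$, and write $F=\sum_CF_C$ accordingly. By Dirichlet's theorem, each cap has a nonzero $q_C\in\Z^3$ with $|q_C|\ll K^4$ lying within $O(K^{-2})$ of every line through $C$. Put
\[
F':=\sum_C\frac1K\sum_{j=1}^KV_{jq_C}F_C.
\]
By \eqref{eq:invariance}, $\langle F',\psi\rangle_\per=\langle F,\psi\rangle_\per$ up to a negligible error.

As a function of $\zeta$, the Hamiltonian $\Phi_{e_4,jq_C}$ depends only on $jq_C$ modulo $\R\bu$, which is $O(1/K)$. So its flow fixes $\bu$, translates $\bn$, and moves $\zeta$ very little. Hence $F'$ is microlocalized in $\mathcal C$ modulo $\Z^3$. By Cauchy--Schwarz and Proposition \ref{prop:flat}, $\|F'\|_\per^2\geq h^{-6}/\Lambda$ with $\Lambda\preceq1$ independent of $K$.

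The summands for different caps have boundedly overlapping Fourier supports. When we expand the square, the diagonal terms contribute $O(\|F\|^2_\per/K)$. So $|\langle V_wF_C,F_C\rangle_\per|\succeq h^{-6}$ for some $C$ and some tame $w\neq0$. Egorov's theorem and a partition of unity for $\Z^3$ put this in the form \eqref{eq:impossible}. This contradiction proves Theorem \ref{thm:main}.

\section{Preliminaries}
\subsection{Semiclassical calculus}\label{sec:calculus}
We use the standard calculus \cite[Ch.~4, 9, 11]{Zw}, only at scales $\rho\geq h^{1/10}$. Products and adjoints of quantized symbols are then given by the principal terms, with errors $O(h^{1/2})$. Up to negligible terms, these errors respect supports.

A \emph{tame Fourier integral operator} is one given, on balls of some radius $T^{-o(1)}$, by a bounded product of oscillatory integral operators with tame nondegenerate generating functions and tame amplitudes. Such operators obey Egorov's theorem. If the canonical map is $C^1$-close to the identity, with generating function $x\cdot p+S(x,p)$, then stationary phase shows that the operator has left symbol $b\exp(iS/h)$ with $b$ tame.

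All constants depend polynomially on finitely many derivatives. So the same facts hold for $\sigma(g)$ with $\|g\|\leq R\leq h^{-c}$, with losses $R^{O(1)}$.

\subsection{Intertwining operators}
\subsubsection{}
Let $\sigma_3$ be the principal series of $\GL_3^+(\R)$ on $L^2(\F_3)$ with parameters $(0,\mu_2,\mu_3)$. Both $\sigma_3$ and $\pi_\infty$ are induced from the stabilizer of $\R e_1$, from representations $1\boxtimes\sigma_2$ and $1\boxtimes\pi_2$. In the Maass case $\pi_2$ is the principal series with parameters $\pm iT$, and we put $\varsigma=1$. In the holomorphic case it is the discrete series with parameters $\pm T$, and we put $\varsigma=-1$.

Let $\iota:\sigma_2\to\pi_2$ be the unitary identification of Kirillov models. For $\bar u=(0,1)g$ put $\iota_{\bar u}:=\pi_2(g)^{-1}\iota\,\sigma_2(g)$. For $0\neq u\in\R^3$ define a unitary map $J_u:\sigma_3\to\pi_\infty$ by
\[
(J_uF)(g):=\iota_{\overline{ug^{-1}}}F(g),
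\]
where the bar denotes reduction modulo $e_1$. Then
\begin{equation}\label{eq:equiv}
J_{ug}=\pi_\infty(g)^{-1}J_u\,\sigma_3(g).
\end{equation}
In particular, $J_u$ depends only on the direction of $u$, up to a scalar of modulus one. Put $U_{u',u}:=J_{u'}^{-1}J_u$.

\subsubsection{}
Use coordinates on $\F_3$ in which $\theta$ is spanned by $(1,x_1,x_2)$ and $F_2$ contains $(0,1,y)$. Let $p_1,p_2,\eta$ be the dual variables. We call $\zeta$ \emph{transverse to $u$} if $u,u\zeta,\theta$ span $\R^3$. For $u=e_3$, in this chart, that means $\eta\neq0$.

Let $E^\pm$ be the nilpotent generators of $\mathfrak{sl}_2$. In both Kirillov models $E^+$ acts by $i\eta/h$, and the Casimir eigenvalue then determines $E^-$. Since $T^2=h^{-3}$, this gives, where $\eta\neq0$,
\begin{equation}\label{eq:casimir}
h\,\iota^{-1}\pi_2(E^-)\iota=\frac{i\varsigma}{h\eta}+\Op(b),\qquad b=-iy^2\eta+O(h^{1-o(1)}).
\end{equation}

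\begin{lemma}\label{lem:local}
Let $2\leq R\leq h^{-c}$ and $|u_1|,|u_2|\leq hRu_3$. Where the coordinates and $1/\eta$ are at most $R$,
\[
U_{e_3,u}=\Op(b_u)\exp\Big(-i\varsigma\,\frac{u_2-x_1u_1}{h^2u_3\,\eta}\Big)
\]
up to a negligible error. Here $b_u$ is a symbol at scale $R^{-O(1)}$, jointly in the phase variables and in $u_1/hu_3$, $u_2/hu_3$, $\log u_3$.
\end{lemma}
\begin{proof}
The image of $u$ modulo $\theta$ is $(u_3-x_2u_1)(hs,1)$, where
\[
hs=\frac{u_2-x_1u_1}{u_3-x_2u_1}=\frac{u_2-x_1u_1}{u_3}+O(h^2R^{O(1)}).
\]
Up to a value of the central character, the operator on the fiber over $\theta$ is therefore $\iota^{-1}\pi_2(\exp(-hsE^-))\iota\,\sigma_2(\exp(hsE^-))$. The last factor is pseudodifferential. By \eqref{eq:casimir}, the rest is the propagator at time $s\ll R^{O(1)}$ for the Hamiltonian $\varsigma/\eta$, with a lower order term. The flow preserves $\eta$. Factor out $\exp(-i\varsigma s/h\eta)$ and solve the transport equations to all orders. Unitarity and Duhamel's formula make the remainder negligible.
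\end{proof}

\subsection{The operators $V_w$}\label{sec:Vw}
Let $\hat F(u)\in L^2(\F_3)$ be the Fourier transform in $\bn$ of $F\in L^2(\R^3\times\F_3)$. An element $g\in\GL_3^+(\R)$ acts by $\hat F(u)\mapsto(\det g)^{1/2}\sigma_3(g)\hat F(ug)$. Define
\[
(V_wF)^\wedge(u+w):=U_{u+w,u}\hat F(u).
\]
By \eqref{eq:equiv}, conjugation by $g$ takes $V_w$ to $V_{wg^{-1}}$. Translations in $\bn$ commute with $V_w$ up to scalars.

Here $\bu=2\pi hu$. Choose locally a rotation, smooth in $\bu$, that takes the direction of $\bu$ to $e_3$. This is a tame change of variables in $(\bu,\text{flag})$. After it, Lemma \ref{lem:local} writes $V_w$ as a tame pseudodifferential operator times the multiplier
\[
\exp\Big(\frac{2\pi i\varsigma}{h}\cdot\frac{w_2-x_1w_1}{|\bu|\,\eta}\Big).
\]
The last fraction is the coefficient of $\bu\zeta$ when $w$ is written in the basis $\bu,\bu\zeta,\theta$. On the cyclic set it equals \eqref{eq:Phi}. So $V_w$ is a tame Fourier integral operator with the stated canonical map. This holds at every tame point where $\bu,\bu\zeta,\theta$ is a tame basis, even if $\bu\zeta^2$ is small.

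\subsection{Parseval's formula}
Put $H:=\SL_3(\R)$ and $[H]:=\SL_3(\Z)\backslash H$. Normalize the Whittaker functions $W_v$ of $\sigma_3$ so that restriction to the mirabolic subgroup is unitary \cite{JS}. For $\omega\in S^2$, let $\D_\omega$ be the cubic Casimir element of the stabilizer of $\omega$ in $H$. Suitably normalized, it multiplies $W_v(g)$ by $r^{-3}$ when $e_3g=r\omega$. Its principal symbol is $(2\pi h)^{-3}\det(\omega\zeta^2,\omega\zeta,\omega)$.

Given coefficients $A(l,m,n)$, define an $\SL_3(\Z)$-equivariant family of functionals $\alpha_u$, $0\neq u\in\Z^3$, by
\begin{equation}\label{eq:expansion}
\langle v,\alpha_{le_3}\rangle=\sum_{\gamma}\sum_{m\geq1,\,n\neq0}\frac{A(l,m,n)}{|mn|}\,W_v\big(\mathrm{diag}(lmn,lm,l)\gamma\big).
\end{equation}
Here $\gamma$ runs over $\SL_2(\Z)$ modulo upper unipotent matrices.

Let $v_u$ be vectors depending only on the direction of $u$, up to scalars of modulus one. For two such families $\alpha,\alpha'$, the Rankin--Selberg unfolding gives, with suitable measures,
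\begin{multline}\label{eq:parseval}
\int_{[H]}\sum_uf(ug)\langle gv_{ug},\alpha_u\rangle\overline{\langle gv_{ug},\alpha'_u\rangle}\,dg\\
=\sum_{l,m,n}A(l,m,n)\overline{A'(l,m,n)}\int_{S^2}\langle f_{l^3m^2n,\omega}(\D_\omega)v_\omega,v_\omega\rangle\,d\omega.
\end{multline}
Here $f_{x,\omega}(t):=|t|^{-1}f((x/t)^{1/3}\omega)$ if $x/t>0$, and $f_{x,\omega}(t):=0$ otherwise.

Suppose that $A=A'$ satisfies \eqref{eq:RS} and that $f=1_E$, with $E$ star-shaped of radius $T^{O(1)}$. Summing inside the spectral integral, we see that \eqref{eq:parseval} is
\begin{equation}\label{eq:bessel}
\preceq\vol(E)\sup_\omega\|v_\omega\|^2
\end{equation}
up to a negligible error. This uses $\|\D_\omega v_\omega\|\leq T^{O(1)}$, which holds for all vectors below.

\subsection{The distribution $\psi$}\label{sec:psi}
For $v\in\pi_\infty$, let $\phi_v$ be the Whittaker-normalized cusp form on $[H]$. For real $u\neq0$ put
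\[
\langle v,\psi_u\rangle:=\phi_{J_uv}(1),\qquad\psi:=\sum_{0\neq u\in\Z^3}\exp(2\pi iu\cdot\bn)\,\psi_u.
\]
We use $\psi_u$ only on points transverse to $u$. There we may quantize so that all test vectors have compact support in $(x_1,x_2,\eta)$, with $\eta\neq0$. Then $J_uv$ is smooth, with Sobolev norms polynomial in $T$. By interpolation and the Sobolev lemma, errors negligible in $L^2$ stay negligible when paired with $\psi_u$.

By definition $\psi_{u'}=U_{u',u}\psi_u$, which is \eqref{eq:invariance}. By \eqref{eq:equiv},
\begin{equation}\label{eq:psiphi}
\langle gv,\psi_u\rangle=\phi_{J_{ug}v}(g).
\end{equation}
Under the mirabolic subgroup of $\GL_3^+(\R)$, the Kirillov model is the sum of two inequivalent irreducible pieces, given by the sign of $\D_{e_3}$. By Schur's lemma, the family $\psi_u$ has the form \eqref{eq:expansion} with $A(l,m,n)=\lambda_{\mathrm{sgn}(n)}A_\pi(m,|n|)$ and $|\lambda_\pm|=1$.

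Thus \eqref{eq:bessel} gives
\begin{equation}\label{eq:siegel}
\int_{[H]}|\phi_v(g)|^2\,\#\{0\neq u\in\Z^3:ug\in E\}\,dg\preceq\vol(E)\|v\|^2.
\end{equation}
The same holds for the dual lattice, by passing to the contragredient. By Minkowski's theorem, $\|\phi_v\|\preceq\|v\|$.

Let $(\mathsf f_j)$ be an orthonormal basis of Laplace eigenfunctions on $\F_3$. Take $v=J_{e_3}\Op(b)\mathsf f_j$, with $b=1$ on a large set, and sum over $j$. By \eqref{eq:psiphi}, we obtain
\begin{equation}\label{eq:apriori-psi}
\int_{S^2}\|\Op(a(\omega,\cdot))\psi_\omega\|^2\,d\omega\preceq h^{-3}R^{O(1)}
\end{equation}
whenever $\zeta$, the basis $\omega,\omega\zeta,\theta$ and its inverse are at most $R\leq h^{-c}$ on the support of $a$.

\subsection{The distribution $\beta$}\label{sec:beta}
Let $\langle F,\beta\rangle$ be the value at $1$ of the Whittaker-normalized Eisenstein series attached to $F\in\sigma$. We first check that $\beta$ has polynomial size. Evaluation at $1$ lies in a fixed negative Sobolev space of $\Gamma\backslash G$. By Bessel's inequality for the spectral decomposition, we can choose the shifts $\tau_j$ of \S\ref{sec:reduction}, spaced by $\asymp T^{-10}$, so that the unitarily normalized Eisenstein functional has a fixed negative Sobolev norm at most $T^{O(1)}$. The Whittaker normalization multiplies it by $L$-values on the line $\mathrm{Re}(s)=1$, which are at most $T^{O(1)}$.

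Write $\beta=\sum_u\exp(2\pi iu\cdot\bn)\beta_u$ in the chart. By the Fourier expansion on $\GL_4$, each $\beta_u$ with $u\neq0$ is the sum of degenerate terms and a term $\beta_u^{\mathrm{gen}}$ of the form \eqref{eq:expansion} with $A=A_\Pi$.

For $u=le_3$, the degenerate terms are $\SL_2(\Z)$-translates of functionals invariant under the unipotent radical of a standard maximal parabolic subgroup of $H$. By weight considerations, $\D_{e_3}$ lies in the right ideal generated by the Lie algebra of either radical. So these terms vanish on the image of $\D_{e_3}$. That operator is elliptic on the cyclic set, so $\beta_u=\beta_u^{\mathrm{gen}}$ microlocally there.

Now \eqref{eq:bessel}, with $v_\omega=\Op(b(\omega,\cdot))\mathsf f_j$ and summed over $j$, gives \eqref{eq:apriori} where $\|g_\xi^{\pm1}\|\leq R^{O(1)}$. Any point of size at most $R$ is moved into this set by a signed permutation matrix in $\Gamma$. This proves \eqref{eq:apriori}.

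\section{The correlation}\label{sec:corr}
We prove Proposition \ref{prop:corr}. Let $\Lambda\preceq1$ be large enough. Put $\zeta_0:=E_{21}+E_{32}$ and $t_0:=(2\pi h)^{-3}$.

Let $b$ be a bump function supported within $1/\Lambda$ of $\zeta_0$. Put $v_j:=\Op(b)\mathsf f_j$, and normalize $b$ so that $\sum\|v_j\|^2=t_0$. Let $f_0$ be a bump function on $S^2$ of integral $1$, supported within $h/\Lambda$ of $e_3$. Put
\[
f(r\omega):=V(r^3t_0/N)f_0(\omega),\qquad v_{j,u}:=U_{u,e_3}v_j,\qquad\phi_j:=\phi_{J_{e_3}v_j}.
\]
By \eqref{eq:psiphi}, $\langle gv_{j,ug},\psi_u\rangle=\phi_j(g)$. Consider
\[
I:=\sum_j\int_{[H]}\phi_j(g)\sum_uf(ug)\,\overline{\langle gv_{j,ug},\beta_u^{\mathrm{gen}}\rangle}\,dg.
\]

By Lemma \ref{lem:local}, $v_{j,\omega}$ is microlocalized within $O(1/\Lambda)$ of $\zeta_0$. So $\|(\D_\omega-t_0)v_{j,\omega}\|\ll t_0\|v_j\|/\Lambda$, up to a negligible error. Hence the weight of $x=l^3m^2n$ in \eqref{eq:parseval}, summed over $j$, is
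\[
V(x/N)+O\Big(\Lambda^{-1}\|V\|_{C^1}\min\big(N/|x|,\,N^3/|x|^3\big)\Big).
\]
By \eqref{eq:RS} and \eqref{eq:large}, we get $|I|\succeq h^{-6}$.

Next we remove the cusp. Let $\htt(g)$ be the reciprocal length of the shortest nonzero vector of $\Z^3g$ or its dual. A unit ball contains $O(\htt(g))$ points of $\Z^3g$. The support of $f$ is covered by $\preceq h^{-1}$ unit balls, and $f\preceq h^{-2}$. Thus $\sum_u|f(ug)|\preceq h^{-3}\htt(g)$. By \eqref{eq:siegel},
\[
\sum_j\int_{\htt(g)>Y}|\phi_j(g)|^2\sum_u|f(ug)|\,dg\preceq h^{-6}Y^{-2}.
\]
The corresponding integral for $\beta^{\mathrm{gen}}$, over all of $[H]$, is $\preceq h^{-6}$ by \eqref{eq:parseval}.

Take $Y\preceq1$ large enough. By Cauchy--Schwarz, we may replace $\int_{[H]}dg$ by $\int_H\kappa(g)\,dg$ for a tame cutoff $\kappa$ with tame support. We may then replace $\beta_u^{\mathrm{gen}}$ by $\beta_u$. The result is $\sum_u\langle A_u\beta_u,\psi_u\rangle$, where
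\[
A_u=\int_H\kappa(g)f(ug)\,\sigma_3(g)U_{ug,e_3}\Op(b)\Op(b)^*U_{ug,e_3}^{-1}\sigma_3(g)^{-1}\,dg.
\]
Substitute $g\mapsto k_u^{-1}g$, where the rotation $k_u$ takes $e_3$ to the direction of $u$. The weight then has total mass $\preceq1$ and depends tamely on $\bu=2\pi hu$. By Egorov's theorem, $A_u=\Op(a(\bu,\cdot))$ with $a$ tame and supported on a tame cyclic region. \qed

\section{Flatness of $\psi$}
\subsection{Unipotent invariance}
Let $\mathsf u(s):=\exp(sE_{23})$. We use the following weak form of Yang's theorem \cite[Thm.~1.2]{Ya}. \emph{There are $c>0$ and a Sobolev norm $\mathcal S$ such that, for large $S$ and each $g\in[H]$, one of the following holds.}
\begin{enumerate}
\item \emph{For all $F\in C_c^\infty([H])$,}
\[
\frac1S\int_{-S/2}^{S/2}F(g\mathsf u(s))\,ds=\int F+O(S^{-c}\mathcal S(F)).
\]
\item \emph{For some diagonal $d\in H$ with $\|d^{\pm1}\|\leq S^2$, the lattice $\Z^3gd$ or its dual has a nonzero vector of length $O(S^{-1/10})$.}
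\end{enumerate}

\begin{lemma}\label{lem:real-u}
There is $c_0>0$ such that, for symbols $a(\bu,\zeta)$ at scale $h^{c_0}$ on a tame cyclic region,
\[
\int_{\R^3}\|\Op(a(\bu,\cdot))\psi_{\bu}\|^2\,d\bu\preceq h^{-3}(\|a\|_2^2+h^{c_0}).
\]
\end{lemma}
\begin{proof}
Put $\rho:=h^{1/100}$. Let $b$ be a bump function on the box around $\zeta_0$ given by
\[
|\eta-1|,\,|x_1|,\,|p_2|\leq\rho^2,\qquad|y|,\,|p_1-1|,\,|x_2|\leq\rho.
\]
Put $B:=\Op(b)\Op(b)^*$ and $m:=(\tr B)^{-1}\sum_j|\phi_{J_{e_3}\Op(b)\mathsf f_j}|^2$. Then $\int m\preceq1$.

Let $X:=E_{23}+\varsigma hE_{32}$. By \eqref{eq:casimir}, near $\zeta_0$ we have
\[
J_{e_3}^{-1}\pi_\infty(X)J_{e_3}=\frac ih\Op(\eta+\eta^{-1}+x_1p_2)+\Op(\text{tame symbol}).
\]
The Poisson bracket of $\eta+\eta^{-1}+x_1p_2$ with $b$ is $O(\rho)$. So the commutator of this operator with $B$ has trace norm $\ll\rho\tr B$. Hence translation by $\exp(sX)$ changes $m$ by $\preceq|s|\rho$ in $L^1$. For $|s|\leq S:=\rho^{-1/2}$, we have $\exp(sX)=\mathsf u(s)(1+O(hS^3))$.

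The set where (2) holds is covered by $O(\log^2S)$ conditions. Each asks that the lattice or its dual have a nonzero point in an ellipsoid of volume $O(S^{-3/10})$. By \eqref{eq:siegel}, this set has $m$-measure $\preceq S^{-3/10}$. Averaging over $s$ and applying Yang's theorem, we get for $F\geq0$
\begin{equation}\label{eq:m-flat}
\int Fm\preceq\int F+h^c\mathcal S(F).
\end{equation}

Fix $|\bu|$. The map $g\mapsto(\text{direction of }e_3g^{-1},\,g\cdot\zeta_0)$ identifies $H$ with the set of cyclic pairs, and it is tame on tame sets. Let $F$ be the periodization of the pullback of $|a|^2$. By \eqref{eq:psiphi},
\[
m(g)=(\tr B)^{-1}\langle gBg^{-1}\psi_u,\psi_u\rangle,\qquad u=e_3g^{-1}.
\]
Integrate first over the $g$ for which $u$ has a given direction $\omega$. By Egorov's theorem, this gives an operator whose symbol is a tame positive multiple of $h^3|a|^2$, with error $O(h^3\rho^{1/2})$. So, by \eqref{eq:apriori-psi},
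\[
h^3\int_{S^2}\|\Op(a(|\bu|\omega,\cdot))\psi_\omega\|^2\,d\omega\preceq\int Fm+\rho^{1/2}.
\]
Since $\mathcal S(F)\leq h^{-O(c_0)}$, the lemma follows from \eqref{eq:m-flat} when $c_0$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flat}}
Let $a$ be a periodic symbol at scale $\rho=h^{c_1}$. Expand $|a|^2=\sum_w\exp(2\pi iw\cdot\bn)a_w(\bu,\zeta)$. Only $|w|\leq\rho^{-2}$ matter. Up to terms of the same shape with an extra factor $h^{1/2}$,
\[
\|\Op(a)\psi\|_\per^2=\sum_w\sum_u\langle\Op(a_w(2\pi hu,\cdot))\psi_u,\psi_{u+w}\rangle.
\]

Insert a partition of unity $1=h^{-2}\int_{S^2}\vartheta_\omega(u)\,d\omega$, where $\vartheta_\omega$ confines the direction of $u$ to within $h/\Lambda$ of $\omega$, with $\Lambda\preceq1$ large enough. Fix $\omega$ and rotate coordinates so that $\omega=e_3$. Write $\psi_u=U_{u,\omega}\psi_\omega$, and likewise for $u+w$. By Lemma \ref{lem:local} and Egorov's theorem, the sum over $u$ becomes $\langle O_{w,\omega}\psi_\omega,\psi_\omega\rangle$, where
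\[
O_{w,\omega}=\sum_u\exp(i\lambda/u_3)\Op(c_u),\qquad\lambda:=-\varsigma\,\frac{w_2-x_1w_1}{h^2\eta}.
\]
Here $u$ runs over a rotated copy of $\Z^3$. The function $c_u$ is a symbol at scale $\rho^{O(1)}$, jointly in $\zeta$ and $(u_1,u_2,hu_3)$. The trivial bound for $O_{w,\omega}$ is $\preceq h^{-1}$. Put $\delta:=h^{c_0}$.

Suppose that $w\neq0$. The pairs $(\omega,\zeta)$ with $|w_2-x_1w_1|\leq2\delta$ form a set of measure $\preceq\delta^{1/2}$. By Lemma \ref{lem:real-u} and \eqref{eq:apriori-psi}, they contribute $\preceq h^{-6}\delta^{1/4}\rho^{-O(1)}$.

On the rest, separate the dependence of $c_u$ on $u$ by Fourier inversion. What remains is a scalar sum, since $\lambda$ is a multiplier in the variables $(x_1,\eta)$. Apply Poisson summation in $u$. There are $\rho^{-O(1)}$ relevant frequencies. In each, the second derivative test bounds the $u_3$-integral by $(h\delta)^{-1/2}\rho^{-O(1)}$, which saves a power of $h$.

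Suppose that $w=0$, and again apply Poisson summation. A frequency $0\neq j\in\Z^3$ is negligible unless $|j|\leq\rho^{-O(1)}$ and $|j\cdot\omega|\leq\delta$. By Lemma \ref{lem:real-u}, these contribute $\preceq h^{-6}\delta\rho^{-O(1)}$. The zero frequency, integrated over $\omega$, gives
\[
(2\pi h)^{-3}\int\langle\Op(a_0(\bu,\cdot))\psi_{\bu},\psi_{\bu}\rangle\,d\bu\preceq h^{-6}(\|a\|_2^2+\delta),
\]
by Lemma \ref{lem:real-u} applied for each $\bn$. It remains to take $c_1$ small in terms of $c_0$. \qed

\section{Truncation of $\beta$}
We prove Proposition \ref{prop:trunc}. Let $X'\preceq1$ be large enough. Choose a tame $\kappa\geq0$ on $G$, supported in a ball $\Omega$ of tame radius, whose periodization $\kappa^\Gamma$ satisfies
\begin{equation}\label{eq:kappa}
\kappa^\Gamma\leq1,\qquad\int_{\Gamma\backslash G}(1-\kappa^\Gamma)\leq1/X'.
\end{equation}

Cover $\Omega\cdot\xi_0$ by cubes $q$ of side $\rho_1:=h^{c_1/2}$, with a partition of unity $\sum\chi_q^2=1$. Call $q$ \emph{heavy} if $\|\Op(\chi_q)\beta\|^2>X''h^{-6}|q|$. By \eqref{eq:apriori}, the heavy cubes have total volume $\preceq1/X''$. Take $X''\preceq1$ large enough. There is then a symbol $0\leq\chi\leq1$ at scale $\rho_1$ that vanishes on the heavy cubes and satisfies $\int_\Omega(1-\chi(g\cdot\xi_0))\,dg\leq1/X'$.

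By G\aa rding's inequality, for symbols $b\geq0$ at scale $\rho\geq\rho_1$ on $\Omega\cdot\xi_0$,
\begin{equation}\label{eq:light}
\langle\Op(\chi b)\beta,\beta\rangle\preceq h^{-6}\Big(\int b+\rho_1/\rho\Big).
\end{equation}

We make $\chi$ almost invariant by averaging. Let $Z_S\subset Z$ be the box $|t_i|\leq S$. Take $S=k^C$ with $C$ a large absolute constant, and put
\[
\bar\chi(\xi):=\sum_{\gamma\in\Gamma}c_\gamma(\xi)\chi(\gamma\cdot\xi),\qquad c_\gamma(\xi):=\frac1{|Z_S|}\int_{Z_S}\kappa(\gamma g_\xi z)\,dz.
\]
This is periodic in $\bn$. Replacing $g_\xi$ by any other section of size $k^{O(1)}$ translates the box by $k^{O(1)}$, and so changes $\bar\chi$ by $O(k^{-C/2})$. We may therefore extend $\bar\chi$ to all points of size at most $k^{20}$, using other sections and a partition of unity. It is $\Gamma$-invariant there up to the same error. For $\epsilon$ small, it is a symbol at scale $h^{c_1}$. Property (2) follows from Egorov's theorem and \eqref{eq:apriori}.

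The function $1-\bar\chi$ is an average of right translates of
\[
g\longmapsto1-\sum_\gamma\kappa(\gamma g)\chi(\gamma g\cdot\xi_0),
\]
which has integral at most $2/X'$ on $\Gamma\backslash G$. The set $\{g_\xi z:\xi\in\mathcal C,\,z\in Z_1\}$ maps to $\Gamma\backslash G$ with tame multiplicity. So $\int_{\mathcal C}(1-\bar\chi)\leq1/X$.

Finally, let $a$ be a symbol at scale $h^{c_2}:=\rho_1^{1/100}$. Use $\bar\chi^2\leq\bar\chi$, move each term by $\gamma$ using the invariance of $\beta$, and apply \eqref{eq:light}. This gives
\[
h^6\|\Op(a)\beta^\flat\|^2\preceq\sum_\gamma\int c_\gamma|a|^2+k^{O(1)}\rho_1^{99/100}\ll\|a\|_2^2+h^{20c_2},
\]
which is property (1). \qed

\section{Sums of Fourier integral operators}\label{sec:FIO}
For a cube $Q\subset T^*\F_4$ of side $\rho$ and maps $\varkappa,\varkappa'$ defined near it, put
\[
d_Q(\varkappa,\varkappa'):=\frac\rho h\,\sup_Q|\varkappa-\varkappa'|.
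\]
This measures how much the relative phase of their quantizations varies over $Q$.

\begin{lemma}\label{lem:FIO}
There is $A=A(c_2)$ with the following property. Fix $0<\epsilon_1<c_2/3$, and let $Q$ be a cube of side $h^{\epsilon_1}$. For $i$ in a set of at most $M$ indices, let $W_i$ be a tame unitary Fourier integral operator near $Q$, with canonical map $\varkappa_i$, and let $a_i$ be a symbol at scale $h^{\epsilon_1}$ supported in $Q$. Let $F$ be flat at scale $h^{c_2}$ near $Q$ and near each $\varkappa_i(Q)$, with $\|F\|\preceq h^{-3}$.

If every $d_Q$-ball of radius $1$ contains $\varkappa_i$ for at most $h^AM$ indices, then
\[
\sum_i\langle W_i\Op(a_i)F,F\rangle\ll h^{-6+\delta}|Q|M
\]
for some $\delta=\delta(c_2,\epsilon_1)>0$.
\end{lemma}
The point is that $A$ does not depend on $\epsilon_1$.
\begin{proof}
By flatness, each term is $\preceq h^{-6}|Q|$. We call this the trivial bound. Put
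\[
D:=\lceil3/\epsilon_1\rceil,\qquad Y:=h^{-c_2/4},\qquad X:=h^{-1/3D}.
\]
We subdivide $Q$ repeatedly, with smooth partitions of unity. Each step divides the side by $Y^{1/2D}$, and we stop once it is at most $h^{c_2/3}$. There are at most $3D$ steps, and all sides are at least $h^{c_2/2}$.

On each cube $P$ that occurs, $\varkappa_i$ agrees with a polynomial of degree $D$ up to $O(h^2)$. We draw three consequences.
\begin{enumerate}
\item If $P'$ is a child of $P$, then $d_{P'}\leq2$ implies $d_P\leq Y$.
\item A $d_P$-ball of radius $R\geq2$ is covered by $R^{O_D(1)}$ balls of radius $1$.
\item On a final cube, the Taylor polynomial of degree $\lceil6/c_2\rceil$ suffices. So all the $\varkappa_i$ are covered by $h^{2-A}$ balls of radius $1$, with $A=A(c_2)$.
\end{enumerate}

\emph{Sorting the indices.} We attach a set of indices to each cube $P$ of generation $j$, in such a way that unit $d_P$-balls contain at most $M_j:=X^jh^AM$ of them. For $j=0$ we take all indices.

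Given $P$, remove from its set a \emph{cluster} of more than $XM_j$ indices lying in one ball of radius $Y$. Repeat this for as long as possible. Pass the remaining indices to the children of $P$. By (1), the required property persists. By (3), at most $hM$ indices reach a final cube, and we bound these trivially. It remains to save a power of $h$ over the trivial bound for each cluster $C$.

\emph{Cancellation in a cluster.} Let $\rho$ be the side of $P$, and fix $i_0\in C$. Put $\lambda_i:=\varkappa_{i_0}^{-1}\varkappa_i$. By polynomial approximation,
\[
\partial^\alpha(\lambda_i-\mathrm{id})\preceq Yh\rho^{-1-|\alpha|}\quad\text{on }P.
\]
So \S\ref{sec:calculus} gives
\[
W_{i_0}^{-1}W_i\Op(a_i)=\Op(b_i\exp(iS_i/h)),
\]
where $a_i$ is now cut off to $P$, and $b_i$ is a symbol at scale $\rho$. The gradient of $S_i$ is the symplectic dual of $\lambda_i-\mathrm{id}$, up to $\preceq Y^2h^2\rho^{-3}$.

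Rescale $P$ to the unit cube. Then $(S_i-S_{i'})/h$ is, up to $o(1)$, a polynomial of degree $D+1$ whose nonconstant part has norm $\succeq d_P(\varkappa_i,\varkappa_{i'})-1$. Put $b:=\sum_{i\in C}b_i\exp(iS_i/h)$. Van der Corput's estimate for polynomial phases and (2) give, for any $R\geq2$,
\begin{align*}
\|b\|_2^2&\preceq|P|\sum_{i,i'\in C}\big(1+d_P(\varkappa_i,\varkappa_{i'})\big)^{-1/(D+1)}\\
&\preceq|P|\,|C|^2\big(R^{-1/(D+1)}+R^{O_D(1)}/X\big).
\end{align*}
Taking for $R$ a small power of $X$ saves a power of $h$.

Now $b/|C|$ is a symbol at scale $\rho/Y\geq h^{c_2}$. So flatness gives $\|\Op(b)F\|\preceq h^{-3+\delta}|P|^{1/2}|C|$. The vector $W_{i_0}\Op(b)F$ is microlocalized near $\varkappa_{i_0}(P)$, where $F$ has norm $\preceq h^{-3}|P|^{1/2}$. Cauchy--Schwarz completes the proof.
\end{proof}

\section{The basic estimate}\label{sec:basic}
We prove Proposition \ref{prop:basic}. Assume \eqref{eq:impossible}, and regard $w$ as an element of $\Z^4$.

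\subsection{Many conjugates on one region}
Put
\[
\bd:=\mathrm{diag}(k^{3/4},k^{-1/4},k^{-1/4},k^{-1/4}),\qquad\xi_k:=\bd\cdot\xi_0=k^{-1}E_{21}+E_{32}+E_{43}.
\]
Take $\kappa$ as in \eqref{eq:kappa}, with a new $X'\preceq1$ large enough, and put
\[
a_\gamma(\xi):=\frac{a(\xi)}{|Z_1|}\int_{Z_1}\kappa(\gamma g_\xi z\bd^{-1})\,dz.
\]
Right translation by $\bd^{-1}$ preserves measure, so $\|a-\sum_\gamma a_\gamma\|_2^2\preceq1/X'$. By flatness, we may replace $a$ by $\sum a_\gamma$.

On the support of $a_\gamma$, the element $\gamma g_\xi\bd^{-1}$ is tame. So each $\xi$ lies in $\preceq1$ supports, there are $O(k^{16})$ terms, and all have $\|\gamma^{\pm1}\|\leq k$. By property (2) of $\beta^\flat$,
\begin{equation}\label{eq:K}
|\langle\K\beta^\flat,\beta^\flat\rangle|\succeq h^{-6},\qquad\K:=\sum_\gamma V^\gamma\Op(a^\gamma).
\end{equation}
Here $V^\gamma:=\sigma(\gamma)V_w\sigma(\gamma)^{-1}$, and $a^\gamma:=a_\gamma\circ\gamma^{-1}$ is a symbol at scale $k^{-O(1)}$. The supports of the $a^\gamma$ have total volume $\preceq1$.

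The key fact is that $V^\gamma$ is \emph{tame} near the support of $a^\gamma$, although $\gamma$ is not. Indeed, $\gamma=g\,\bd g_\xi^{-1}$ with $g$ tame. The element $\bd g_\xi^{-1}$ preserves the ray through $e_4$. So it conjugates $V_w$ to a scalar multiple of $V_{w'}$, where $w'$ is a tame multiple of $wg_\xi\,\mathrm{diag}(k^{-1},1,1,1)$ modulo $e_4$. By \S\ref{sec:Vw}, $V_{w'}$ is tame near $\xi_k$.

The canonical map $\varkappa^\gamma$ of $V^\gamma$ is the flow of $\Phi_{e_4\gamma^{-1},w\gamma^{-1}}$. This Hamiltonian depends only on $\theta$ and on the nilpotent $\bar\xi$ induced on $\R^4/\theta$. So the flow preserves $\theta$, and it acts on $\bar\xi$ by the flow of the three-dimensional analogue of \eqref{eq:Phi}.

Conjugation by $\bd$ takes tame elements preserving $\R e_1$ to tame elements. So $\gamma g_\xi\bd^{-1}$ is also tame when $\xi$ lies in the image of the support of $a_\gamma$ under the canonical map of $V_w$. Hence the supports of the $a^\gamma$ and their images all lie in $\mathcal T:=\Omega'\cdot\xi_k$, for a ball $\Omega'$ of tame radius. Up to tame factors, Liouville measure on $\mathcal T$ is $k^{-1}$ times the image of Haar measure on $\Omega'$.

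\subsection{Distribution of the parameters}
Call $\gamma$ \emph{active} at $g\in\Omega'$ if $g\cdot\xi_k$ is within $k^{-C}$ of the support of $a^\gamma$ or its image. Here $C$ is a large absolute constant. The \emph{parameter} of $\gamma$ at $g$ is
\[
k^{-1/4}(e_4\gamma^{-1}g,\;w\gamma^{-1}g)\bmod e_1\ \in\R^6.
\]
Since $\Phi_{e,w}$ is unchanged when $(e,w)$ is scaled, the parameter determines the action of $g^{-1}\varkappa^\gamma g$ on $\bar\xi$.

The stabilizer of $\xi_k$ consists of the elements $\pm(1+t_1\xi_k+t_2\xi_k^2+t_3k^{-1}E_{41})$. So if $\gamma$ is active at $g$, then
\[
x:=\gamma^{-1}g\bd\exp(sE_{41})
\]
is tame for all $s$ in a unit interval inside $[-\Lambda k,\Lambda k]$, where $\Lambda\preceq1$. The parameter is $(e_4x,wx)\bmod e_1$, which is a tame submersion as a function of $x$.

Let $B\subset\R^6$ be a box of side $\epsilon_0:=k^{-c_3}$. The number of active $\gamma$ with parameter in $B$ is then at most
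\[
N_B(g):=\int_{|s|\leq\Lambda k}F_B(g\bd\exp(sE_{41}))\,ds
\]
for a smooth $F_B\geq0$ on $\Gamma\backslash G$, with $\int F_B\preceq\epsilon_0^6$ and Sobolev norm $\epsilon_0^{-O(1)}$. In the same way, the total number of active $\gamma$ is always $\preceq k$.

Matrix coefficients of smooth functions of mean zero on $\Gamma\backslash G$ decay polynomially \cite[\S2.4]{KM}. So $N_B$ has variance $\ll k^{2-c}\epsilon_0^{-O(1)}$. Fix $c_3$ small. By Chebyshev's inequality,
\begin{equation}\label{eq:count}
N_B(g)\preceq k\epsilon_0^6\quad\text{for all $B$}
\end{equation}
outside a set of $g\in\Omega'$ of measure $O(k^{-c})$.

Choose a cutoff at scale $k^{-C}$ equal to $1$ on the points $g\cdot\xi_k$ with $g$ satisfying \eqref{eq:count}, and supported near them. Multiply $a^\gamma$ by this cutoff and by its pullback under $\varkappa^\gamma$. The squared $L^2$-norms of the parts removed have sum $\preceq k^{-1}\cdot k\cdot k^{-c}$. By flatness and Cauchy--Schwarz, \eqref{eq:K} persists. So we may assume \eqref{eq:count} near all supports and their images.

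\subsection{Words}
Let $F$ be $\beta^\flat$ cut off to a slight enlargement of $\mathcal T$, so that $\|F\|^2\preceq h^{-6}/k$. By \eqref{eq:K} and the spectral theorem, for each fixed even $r$,
\begin{equation}\label{eq:power}
\langle(\K^*\K)^{r/2}F,F\rangle\succeq k^{r-1}h^{-6}.
\end{equation}
Expand the left side into words $(\gamma_1,\dots,\gamma_r)$. By Egorov's theorem, each word has the form $W\Op(b)$, with $W$ a tame unitary Fourier integral operator. Partition $\mathcal T$ smoothly into cubes $Q$ of side $k^{-C_0}$, with $C_0$ a large absolute constant.

Fix $Q$, with center $g\cdot\xi_k$. A word contributes on $Q$ only if each letter is active at the corresponding point of the orbit of the center. All these points have the same $\theta$. We record the parameters of the word, in the frame $g$, as a vector $p\preceq1$ in $\R^{6r}$. Applying \eqref{eq:count} letter by letter, we find that
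\begin{equation}\label{eq:words}
\text{each $\epsilon_0$-box in $\R^{6r}$ contains $p$ for $\preceq k^r\epsilon_0^{6r}$ words.}
\end{equation}
In particular there are $\preceq k^r$ words on $Q$. So the trivial bound matches \eqref{eq:power}, and any power saving gives a contradiction.

\subsection{Jets}
Work on the regular nilpotent orbit of $\mathfrak{sl}_3(\R)$. Put $b_i:=e\bar\xi^{\,i}$ and write $w=\sum w_ib_i$, so that $\Phi_{e,w}=w_2$. A direct calculation shows that, up to the sign of $s$, the flow at time $s$ is
\[
b_1\mapsto b_1+sw_2b_0,\qquad b_2\mapsto b_2+s(w_2b_1+w_1b_0).
\]
So the $\ell$-jet at $\zeta_0$ of the map induced by a word is a fixed rational function $\mathcal J(p)$. This function is tame near the parameters of contributing words.

\begin{lemma}\label{lem:jets}
If $r\leq\ell^2/2$, then $\mathcal J$ has generic rank at least $r$.
\end{lemma}
\begin{proof}
Differentiate at a point where all the vectors $w$ vanish. It is then enough to show that the $(\ell+1)$-jets at $\zeta_0$ of the functions $\Phi_{e,w}$ span a space of dimension at least $\ell^2/2$ modulo constants.

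Identify $\R^3$ with $\R[x]/x^3$, so that $\zeta_0$ is multiplication by $x$. Then $\Phi_{e,w}(g\cdot\zeta_0)$ is the derivative in the direction $w$ of $e\mapsto\lambda(eg)$, where
\[
\lambda(f_0+f_1x+f_2x^2):=f_2/f_0-f_1^2/2f_0^2.
\]
Restrict to the $g$ that replace $f_0$ by $f_0+s_1f_1+s_2f_2$. At $e=1+y_1x+y_2x^2$, the coefficient of $s_1^is_2^j$ in $\lambda(eg)$ is
\[
\pm\binom{i+j}i\,y_1^iy_2^j\Big(y_2-\frac{i+j+1}2\,y_1^2\Big).
\]
These polynomials have distinct leading monomials $y_1^{i+2}y_2^j$. So no nontrivial combination of them is constant. Hence the $\Phi_{e,w}$ realize every jet in $(s_1,s_2)$, and that space has dimension greater than $\ell^2/2$ modulo constants.
\end{proof}

Take $\ell:=\lfloor1/(4C_0\epsilon)\rfloor$, and let $r$ be the largest even integer at most $\ell^2/2$. Let $\Theta$ be the numerator of a nonzero $r\times r$ minor of $d\mathcal J$. It is a fixed nonzero polynomial. By \eqref{eq:words}, there are $O(k^{r-c(r)})$ words with $|\Theta(p)|\leq\epsilon_0^{1/2}$, for some $c(r)>0$. We bound these trivially.

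Consider the other words whose maps lie in one unit $d_Q$-ball. Their $\ell$-jets agree to within $\preceq hk^{C_0(\ell+1)}\leq h^{1/2}$. So their $\epsilon_0$-boxes lie in a set on which the minor is $\succeq\epsilon_0^{1/2}$ and $\mathcal J$ varies by $\preceq\epsilon_0$. By a change of variables and B\'ezout's theorem, this set has measure $\preceq\epsilon_0^{r-1/2}$. By \eqref{eq:words}, the ball contains at most
\[
k^r\epsilon_0^{r-1}=k^rh^{c_3\epsilon(r-1)}
\]
words.

Since $r\gg\epsilon^{-2}$, the exponent exceeds $A(c_2)$ once $\epsilon$ is small enough. Lemma \ref{lem:FIO} then applies, with $\epsilon_1=C_0\epsilon$ and $M=k^rT^{o(1)}$. Summing over $Q$, we find that the left side of \eqref{eq:power} is $O(k^{r-1}h^{-6+\delta})$ for some $\delta>0$. This contradiction proves Proposition \ref{prop:basic}. \qed

\begin{thebibliography}{NPS}
\bibitem[BR]{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).
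\bibitem[BB]{BB} V. Blomer and J. Buttcane, \emph{On the subconvexity problem for $L$-functions on $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).
\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. 171 (2008).
\bibitem[Do]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).
\bibitem[HL]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem[HS]{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010).
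\bibitem[Hu]{Hu} B. Huang, \emph{Effective quantum unique ergodicity on the modular surface}, arXiv:2612.22318.
\bibitem[IL]{IL} H. Iwaniec and Xiaoqing Li, \emph{The orthogonality of Hecke eigenvalues}, Compos. Math. 143 (2007).
\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[Ju]{Ju} J. Jung, \emph{Quantitative quantum ergodicity and the nodal domains of Hecke--Maass cusp forms}, Comm. Math. Phys. 348 (2016).
\bibitem[KY]{KY} R. Khan and M. Young, \emph{Moments and hybrid subconvexity for symmetric-square $L$-functions}, arXiv:2009.08419.
\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. 171 (1996).
\bibitem[Li]{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
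\bibitem[Lin]{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem[LS]{LS} W. Luo and P. Sarnak, \emph{Mass equidistribution for Hecke eigenforms}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[MV]{MV} Ph. Michel and A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem[N1]{N1} P. Nelson, \emph{Bounds for twisted symmetric square $L$-functions via half-integral weight periods}, arXiv:1912.06004.
\bibitem[N2]{N2} P. Nelson, \emph{Subconvex equidistribution of cusp forms: reduction to Eisenstein observables}, Duke Math. J. 168 (2019).
\bibitem[N3]{N3} P. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.
\bibitem[NPS]{NPS} P. Nelson, A. Pitale and A. Saha, \emph{Bounds for Rankin--Selberg integrals and quantum unique ergodicity for powerful levels}, J. Amer. Math. Soc. 27 (2014).
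\bibitem[NV]{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem[Qi]{Qi} Z. Qi, \emph{The second moment of $\GL_3\times\GL_2$ $L$-functions at special points}, preprint (2024).
\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).
\bibitem[Sa]{Sa} P. Sarnak, \emph{Estimates for Rankin--Selberg $L$-functions and quantum unique ergodicity}, J. Funct. Anal. 184 (2001).
\bibitem[So]{So} K. Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).
\bibitem[ST]{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. 168 (2019).
\bibitem[Wa]{Wa} T. Watson, \emph{Rankin triple products and quantum chaos}, thesis, Princeton University, 2002.
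\bibitem[Ya]{Ya} L. Yang, \emph{Effective version of Ratner's equidistribution theorem for $\SL(3,\R)$}, Ann. of Math. 202 (2025); arXiv:2208.02525.
\bibitem[Yo]{Yo} M. Young, \emph{The second moment of $\GL(3)\times\GL(2)$ $L$-functions at special points}, Math. Ann. 356 (2013).
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
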